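# Self-dual four-manifolds with positive Ricci curvature: existence and finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** LeBrun, Nayatani and Nitta asked whether $n\mathbb{CP}^2$ admits a self-dual metric of positive Ricci curvature when $n\ge4$. We show that it does for every $n\le10$. Ten is the exact threshold for LeBrun's conformal classes with clustered centres. For large $n$, no LeBrun class contains a metric with $\mathrm{Ric}\ge0$. This follows from a general finiteness theorem: noncollapsed Bach-flat four-manifolds with bounded diameter and only a lower Ricci bound have bounded Betti numbers.

## 1. Introduction

A closed self-dual four-manifold with positive Ricci curvature is homeomorphic to a connected sum $n\mathbb{CP}^2$. LeBrun, Nayatani and Nitta [LNN] observed this, constructed such metrics for $n=2,3$, and asked what happens for $n\ge4$.

The best previous results are the following.

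* Chang, Gursky and Yang [CGY] proved that a conformal class with positive Yamabe constant and $\int(s^2/12-|\mathrm{Ric}_0|^2)>0$ contains a metric with $\mathrm{Ric}>0$. For a self-dual class on $n\mathbb{CP}^2$ the integral is $8\pi^2(4-n)$, so their theorem stops at $n=3$. To my knowledge no example with $n\ge4$ was known.
* Without self-duality every $n$ occurs [SY]. Perelman [P] achieved this with bounded diameter and volume bounded below.
* Cheeger and Naber [CN] proved diffeomorphism finiteness for noncollapsed four-manifolds with bounded diameter and a *two-sided* Ricci bound. The compactness theory of Tian and Viaclovsky [TV] for Bach-flat metrics *assumes* constant scalar curvature and an $L^2$ curvature bound.

LeBrun [L] associates a self-dual conformal class on $n\mathbb{CP}^2$ to any $n$ distinct points, the *centres*, in hyperbolic space $\mathcal H^3$.

**Theorem A.** *For every $n\le10$, the manifold $n\mathbb{CP}^2$ admits self-dual metrics of positive Ricci curvature. More precisely, fix $o\in\mathcal H^3$ and distinct $a_1,\dots,a_n\in T_o\mathcal H^3$. For all small $\varepsilon>0$, the LeBrun class with centres $\exp_o(\varepsilon a_j)$*

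1. *contains a metric with $\mathrm{Ric}>0$ if $n\le10$;*
2. *contains no metric with $\mathrm{Ric}\ge0$ if $n\ge11$.*

**Theorem B.** *There is an $n_0$ such that no LeBrun class with more than $n_0$ centres, however they are placed, contains a metric with $\mathrm{Ric}\ge0$.*

The next theorem assumes no symmetry. Recall that self-dual metrics are Bach-flat.

**Theorem C.** *Let $(M^4,g)$ be closed, connected and oriented.*

1. *If $g$ is Bach-flat, $\mathrm{Ric}\ge-3$, $\mathrm{vol}\ge v>0$ and $\mathrm{diam}\le D$, then the total Betti number of $M$ over any field is at most $C(v,D)$.*
2. *If $M$ is simply connected, $g$ is self-dual, $\mathrm{Ric}\ge0$, and the Yamabe constant is at least $\mathcal Y>0$, then $b_2(M)\le C(\mathcal Y)$.*

For self-dual metrics the signature formula turns these into a priori bounds on $\int|W|^2$. In particular, Perelman's examples have no self-dual analogue. The volume bound in C(1) cannot be dropped, because there are positive Einstein metrics with arbitrarily large $b_2$ [O].

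The constants in Theorems B and C are not explicit. I do not decide whether $n\mathbb{CP}^2$ has some self-dual metric with $\mathrm{Ric}>0$ for a given $n\ge11$. Any sequence of examples with $n\to\infty$ must leave LeBrun's family, and its Yamabe constants must tend to zero.

Throughout, $\Delta=\operatorname{tr}\nabla^2$, and $c,C$ denote positive constants that may change from line to line.

## 2. LeBrun's conformal classes

In dimension four,
$$\mathrm{Ric}(e^{2f}g)=\mathrm{Ric}(g)-2\nabla df-(\Delta f)g-2(|df|^2g-df^2).\tag{1}$$
The right side is concave in $f$.

We recall the following facts from [L] and [LNN]. Let $h$ be the hyperbolic metric, $p_1,\dots,p_n$ the centres, and $r_j=d(p_j,\cdot)$. Put
$$V=1+\sum_j\frac1{e^{2r_j}-1},\qquad g_0=Vh+V^{-1}\theta^2,\qquad d\theta=\star dV,$$
where $\theta$ is a connection form on a circle bundle.

After adding a fixed point over each centre, $g_0$ is a smooth complete metric on $M\setminus\Sigma$. Here $M=n\mathbb{CP}^2$, and $\Sigma$ is a fixed two-sphere lying over $\partial\mathcal H^3$. The projection $\pi:M\setminus\Sigma\to\mathcal H^3$ and the functions $r_j$ are smooth on $M\setminus\Sigma$.

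In any half-space model $h=z^{-2}(dx^2+dy^2+dz^2)$, the metric $z^2g_0$ is scalar-flat. It extends smoothly, as do $x,y,z^2$, to $M$ minus one point. If $r$ is the distance from $o=(0,0,1)$ and $t=e^{-2r}$, then
$$t(1+t)^{-2}=z^2(1+x^2+y^2+z^2)^{-2}.$$
Hence near $\Sigma$ the function $t$ is smooth and $tg_0$ is a smooth metric.

Set $L=\log V$, $\vartheta=V^{-1}\theta$ and $\bar g=h+\vartheta^2=V^{-1}g_0$. For a function $\psi$ on the base, [LNN, Proposition 2.3] reads
$$\mathrm{Ric}(e^{-2\psi}g_0)=\mathcal D\psi-2h-2(|d\psi|^2\bar g-d\psi^2),\tag{2}$$
where
$$\mathcal D\psi=(\Delta\psi)\bar g+2\nabla d\psi+\langle dL,d\psi\rangle(h-\vartheta^2)-2\,dL\odot d\psi+2\star(dL\wedge d\psi)\odot\vartheta .$$
All operations on the right refer to $h$, and $a\odot a=a^2$. Note the chain rule
$$\mathcal D\chi(\psi)=\chi'\,\mathcal D\psi+\chi''\,(|d\psi|^2\bar g+2\,d\psi^2).\tag{3}$$

Suppose the class contains a metric with $\mathrm{Ric}\ge0$. By concavity of (1), averaging the logarithm of the conformal factor over the circle gives an invariant metric $e^{2f}g_0$ with $\mathrm{Ric}\ge0$. Foliate $\mathcal H^3$ by concentric spheres or horospheres, with unit normal coordinate $r$ and principal curvature $\kappa$. Half the trace of (2) along the leaves gives
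$$0\le-2-f_{rr}-4\kappa f_r-2f_r^2-L_rf_r-2\Delta_Tf-|d_Tf|^2,\tag{4}$$
where $T$ denotes operations along the leaves. For spheres, $\kappa=\coth r$. For horospheres with coordinate $\log z$, we have $\kappa=-1$.

## 3. Proof of Theorem A

### 3.1. The radial model

Put all the centres at $o$. With $r=d(o,\cdot)$, $t=e^{-2r}$ and $k=n-1$, we have
$$V_0=\frac{1+kt}{1-t},\qquad L_0=\log V_0,\qquad q:=-\frac{dL_0}{dr}=2t\Big(\frac1{1-t}+\frac k{1+kt}\Big).$$
Take $\psi=\Psi(r)$ with $\Psi(0)=0$ and $\Psi'(r)=P(t)$. Dots denote $t$-derivatives. By (2), the Ricci tensor is diagonal with respect to $\bar g$. Its radial, spherical and fibre entries are
$$\begin{aligned}
R_1&=-6t\dot P+(2\coth r+q)P-2,\\
R_2&=-2t\dot P+(4\coth r-q)P-2P^2-2,\\
R_3&=-2t\dot P+(2\coth r+q)P-2P^2.
\end{aligned}$$

**Lemma 1.** *If $1\le n\le10$, there is a smooth $w$ on $[0,1]$ such that $P=1-tw$ is positive on $[0,1]$ and $R_1,R_2,R_3\ge ct$.*

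*Proof.* Substituting $P=1-tw$ gives
$$\frac{R_2}{2t}=w+t\dot w-tw^2+(1-tw)\Big(\frac3{1-t}-\frac k{1+kt}\Big).\tag{5}$$
Let $m=2\sqrt{21}-6$, so that $m^2=48-12m$. Put $\alpha=m-3\in(0,1)$ and $\beta=m+3\in(6,7)$. First take
$$w=\frac6{1+\beta t},\qquad P=\frac{1+\alpha t}{1+\beta t}.$$
The expression (5) decreases with $k$. For $k=9$ it equals
$$\frac{6(1-6t)\big[(1-t)(1+9t)-(1+\alpha t)(1+\beta t)\big]}{(1+\beta t)^2(1-t)(1+9t)}
=\frac{m^2\,t\,(1-6t)^2}{(1+\beta t)^2(1-t)(1+9t)}.$$

Since $\dot P<0$ and $0<P\le1$, we have $R_3\ge qP$. Since $q\ge2t/(1-t)$,
$$\frac{R_1}{2t}\ge-3\dot P-w+\frac{3P}{1-t}\ge\frac3{1+\beta t}\Big(\frac6{1+\beta t}+\frac1{1-t}-2\Big).$$
The last bracket is clearly positive for $t\ge\frac12$. For $t\le\frac12$ it exceeds $\frac43+1-2>0$.

The functions $E_j=(1-t)R_j/t$ extend smoothly to $[0,1]$. We have shown that $E_1,E_3>0$ there, and that $E_2\ge0$ can vanish only at $0$ and $\frac16$.

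Now replace $w$ by $w+\lambda(1-6t)(1-12t)$. At both $t=0$ and $t=\frac16$, the $\lambda$-derivative of (5) equals $1$. So for small $\lambda>0$, the functions $P,E_1,E_2,E_3$ are all positive on $[0,1]$. ∎

Since $\Psi-r=\frac12\int_1^tw$, the factor $e^{-2\Psi}$ is $t$ times a smooth positive function of $t$. Hence $e^{-2\Psi(r)}g_0$ extends smoothly over $\Sigma$ for any configuration of centres.

### 3.2. Separating the centres

Let $p_j=\exp_o(\varepsilon a_j)$ and $r_*=\min_jr_j$.

**Lemma 2.** *There are $c,C,r_0>0$ such that, for all small $\varepsilon$, there is a positive invariant function $\varrho\in C^\infty(M\setminus\Sigma)$ with*
$$\varrho=r\ \text{ on }\{r\ge C\varepsilon\},\qquad |d\varrho|_h\le C,\qquad \mathcal D\varrho\ge \frac c{r_*}\,\bar g\ \text{ on }\{r\le r_0\}.$$

*Proof.* Let $\sigma$ be the distance from a point. If the base is Euclidean and $dL=-d\sigma/\sigma$, then $\mathcal D\sigma=3\sigma^{-1}\bar g$. Therefore
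$$\mathcal D\sigma\ge2\sigma^{-1}\bar g\quad\text{wherever }|\sigma\,dL+d\sigma|\text{ is sufficiently small.}\tag{6}$$
This also holds for a hyperbolic base, where the Hessian of $\sigma$ is larger.

Consider first $\mathbb R^3$ with $V_*=\sum(2|y-a_j|)^{-1}$ and the corresponding operator $\mathcal D_*$. By (6), choose $R>\max|a_j|$ such that $\mathcal D_*|y|>0$ for $|y|\ge R$.

Choose a function $\phi$ that equals $|y-a_j|$ near each $a_j$, is smooth elsewhere, and has no critical points in $\{|y|\le3R\}$. To obtain one, take a Morse extension and push its critical points out of this ball along disjoint arcs that avoid the $a_j$. By (3) and (6), $\mathcal D_*e^{\lambda\phi}>0$ on $\{|y|\le3R\}$ for large $\lambda$. This is in the spirit of Ehrlich's deformations [E].

Let $\chi$ be smooth and convex, constant on $[0,R]$, and equal to the identity on $[2R,\infty)$. Let $\zeta\ge0$ be a cutoff equal to $1$ on $\{|y|\le2R\}$ and to $0$ on $\{|y|\ge3R\}$. For small $\mu>0$, the function
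$$\eta=\chi(|y|)+\mu\,\zeta e^{\lambda\phi}$$
satisfies $\mathcal D_*\eta>0$ on $\mathbb R^3\setminus\{a_j\}$.

Identify $y$ with $\exp_o(\varepsilon y)$, so that $r=\varepsilon|y|$. As $\varepsilon\to0$,
$$\varepsilon^{-2}h\to|dy|^2,\qquad \varepsilon V\to V_*,\qquad r_j/\varepsilon\to|y-a_j|,$$
smoothly on compact subsets of $\mathbb R^3\setminus\{a_j\}$. Using fixed cutoffs, replace $|y-a_j|$ by $r_j/\varepsilon$ near $a_j$ in the definition of $\eta$. Call the result $\eta_\varepsilon$ and put $\varrho=\varepsilon\eta_\varepsilon$.

On those compact sets, $\varepsilon\mathcal D\varrho\to\mathcal D_*\eta$ in orthonormal frames. Where $r_j/\varepsilon$ is small, $|r_jdL+dr_j|=O(r_j/\varepsilon)$. Where $r$ and $\varepsilon/r$ are small, $|r\,dL+dr|=O(r+\varepsilon/r)$. In these last two regions, (3) and (6) give the required bound. ∎

*Proof of A(1).* Take $g=e^{-2\Psi(\varrho)}g_0$, which is a smooth metric on $M$. The function $\Psi'$ lies between positive constants and $\Psi''$ is bounded. So (2), (3) and Lemma 2 give
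$$\mathrm{Ric}(g)\ge(c/r_*-C)\bar g\quad\text{on }\{r\le r_0\}.$$
We have $r_*\le r+C\varepsilon$ and $V\le1+n/(2r_*)$. Hence there is $r'>0$, independent of small $\varepsilon$, such that $\mathrm{Ric}(g)\ge cg$ on $\{r\le r'\}$.

On $\{r\ge r'\}$ we have $\varrho=r$ and $|dL-dL_0|\le C\varepsilon t$. Lemma 1 and (2) give $\mathrm{Ric}(g)\ge(c-C\varepsilon)t\bar g$ there, while $g\le Ct\bar g$.

Thus $\mathrm{Ric}(g)\ge cg$ away from the fixed points of the circle action. By continuity it holds on all of $M$. ∎

### 3.3. Sharpness

*Proof of A(2).* Suppose metrics with $\mathrm{Ric}\ge0$ exist for a sequence $\varepsilon\to0$. Fix $\varphi\in C_c^\infty(0,\infty)$ and put $\omega=V_0\sinh^4r$. Multiply (4), for spheres about $o$, by $\omega\varphi^2$. Integrate against $dr$ times the measure of the unit sphere. Integration by parts gives
$$0\le\int\omega\Big[-2\varphi^2+\big(2\varphi'+(L_0'-L_r)\varphi\big)\varphi f_r-2\varphi^2f_r^2\Big].$$
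Complete the square in $\varphi f_r$ and let $\varepsilon\to0$. This yields $\int\omega(\varphi'^2-4\varphi^2)\,dr\ge0$.

With $\varphi=t\,\xi(t)$ and $U=(1-t)^3(1+kt)$, this inequality becomes
$$\int_0^1(tU\dot\xi^2-\dot U\xi^2)\,dt\ge0 .$$
Since $tU$ vanishes at both endpoints, logarithmic cutoffs extend it to all $\xi\in C^\infty[0,1]$. For $\xi=\frac15+(1-t)^3$ the integral equals
$$\frac{419}{600}-\frac{59}{840}\,k .$$
This is $-17/4200$ at $k=10$, and it decreases with $k$. Hence $n\le10$. ∎

## 4. A uniform Yamabe bound

Theorem B follows from Theorem C(2) and the next proposition. All constants in this section are independent of the number and position of the centres.

**Proposition 3.** *There is $\mathcal Y>0$ such that every LeBrun class containing a metric with $\mathrm{Ric}\ge0$ has Yamabe constant at least $\mathcal Y$.*

*Proof.* **Step 1.** We show that
$$\sum_je^{-2d(o,p_j)}\le C\qquad\text{for every }o\in\mathcal H^3.\tag{7}$$
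Use a half-space model with $o=(0,0,1)$. Put $\tau=\log z$ and $u=f-\tau$. Then (4) and $\Delta V=0$ become
$$L_\tau\le-u_{\tau\tau}-2u_\tau^2-L_\tau u_\tau-2\Delta_Tu-|d_Tu|^2,$$
$$2L_\tau=L_{\tau\tau}+\Delta_TL+|dL|^2 .$$

Fix a smooth compactly supported $\zeta\ge0$ on the closed half-space. Choose it nonincreasing in $z$, with $(\zeta^2)_\tau<0$ on $\overline{B_1(o)}$. Using the measure $dx\,dy\,d\tau$, set
$$J=\int\zeta^2L_\tau,\qquad I=\int\zeta^2|dL|_h^2,\qquad Z=\int|d\zeta|_h^2<\infty .$$

We may integrate by parts without boundary terms. At $z=0$, both $L$ and $|dL|_h$ are $O(z^2)$, and $|du|_h=O(z)$. At $p_j$ we have $|dL|_h=O(1/r_j)$. Also $|du|_h=O(1)$ there, because the differential of a smooth invariant function vanishes at an isolated fixed point. We obtain
$$J\le\int\Big[2\zeta\zeta_\tau u_\tau-2\zeta^2u_\tau^2-\zeta^2L_\tau u_\tau+4\zeta\langle d_T\zeta,d_Tu\rangle-\zeta^2|d_Tu|^2\Big]\le\tfrac14I+4Z,$$
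$$2J=I-2\int\zeta\langle d\zeta,dL\rangle\ge\tfrac34I-4Z .$$
Hence $J\le16Z$. But $J=-\int(\zeta^2)_\tau L$ and $L\ge0$. So $V\le C$ at some point of $B_1(o)$, which implies (7).

**Step 2.** By (7), on $B_2(o)$ we have
$$1\le V\le C+\sum_{d(o,p_j)\le3}\frac1{2r_j},$$
and the sum has at most $C$ terms. So $\sqrt V$ has bounded integral along each geodesic segment in $B_2(o)$. The fibres have length at most $2\pi$. Therefore $\Omega_o=\pi^{-1}B_2(o)$ has $g_0$-diameter at most $C$ and volume at least $c$.

The metric $g_0$ is complete on a noncompact manifold, and $\mathrm{Ric}(g_0)=-2h\ge-2g_0$. The local Sobolev and Dirichlet–Poincaré inequalities under a lower Ricci bound [SC, LS] give
$$\|\phi\|^2_{L^4(g_0)}\le C\int|d\phi|_{g_0}^2\,dv_{g_0},\qquad \phi\in C_c^\infty(\Omega_o).\tag{8}$$

**Step 3.** Let $\phi\in C_c^\infty(M\setminus\Sigma)$ and $d\nu=V^{-1}dv_{g_0}=\theta\wedge dv_h$. Since $s_{g_0}=-6/V$ and $z^2g_0$ is scalar-flat, one sixth of the Yamabe energy of $\phi$ is
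$$Q=\int(|d\phi|_{\bar g}^2-\phi^2)\,d\nu=\int|d\phi-\phi\,d\tau|_{\bar g}^2\,d\nu .$$
Let $\hat\phi$ be the fibrewise $L^2$ norm of $\phi$ with respect to $\theta$. Then
$$Q\ge\int_{\mathcal H^3}(|d\hat\phi|^2-\hat\phi^2)\ge c\|\hat\phi\|_{L^4(h)}^2 .$$
The last inequality is the Sobolev inequality of $\mathbb R^4$ for circle-invariant functions, which is the case $V=1$.

Take a maximal $1$-separated set $\{o_a\}\subset\mathcal H^3$. Choose cutoffs $\chi_a$ equal to $1$ on $B_1(o_a)$, supported in $B_2(o_a)$, with $|d\chi_a|\le2$. Let $Q_a$ be the part of the second integral for $Q$ that lies over $\Omega_{o_a}$. By (8) and bounded overlap,
$$\|\phi\|_{L^4(g_0)}^4\le\sum_a\|\chi_a\phi\|_{L^4(g_0)}^4\le C\sum_a\Big(Q_a+\int_{B_2(o_a)}\hat\phi^2\Big)^2\le C\big(Q^2+\|\hat\phi\|_{L^4(h)}^4\big)\le CQ^2 .$$
Since $\Sigma$ has codimension two, functions supported away from it are dense in $W^{1,2}(M)$. The proposition follows. ∎

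## 5. Bach-flat limits with a lower Ricci bound

We adapt the blow-up arguments of Anderson [A] and Cheeger–Naber [CN]. With no upper Ricci bound the metrics need not converge smoothly anywhere, so we work with the conformal structures instead.

In this section, the manifolds $M$ and $M_i$ are closed, connected, oriented and Bach-flat. A *limit* is a pointed Gromov–Hausdorff limit $X$ of $(M_i,g_i,x_i)$ with $\mathrm{Ric}\ge-3$ and $\inf_i\mathrm{vol}\,B_1(x_i)>0$. It is *nonnegative* if $\mathrm{Ric}(g_i)\ge-o(1)$. We pass to subsequences freely.

We use the following results of Cheeger and Colding [Co, CC1, CC2].

* Volumes of balls converge.
* Tangent cones of limits are nonnegative limits and are metric cones. A nonnegative limit of the form $\mathbb R^3\times C(Y)$ is $\mathbb R^4$.
* A nonnegative limit containing a line splits. If its volume ratio at a point is constant, it is a cone. If that ratio is Euclidean, it is $\mathbb R^4$.
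* On a nonnegative limit, let $(b,\lambda,\omega(b))$ be $(\text{linear coordinate},0,1)$ in the split case, or $(\frac12d(\text{vertex},\cdot)^2,1,2b)$ in the cone case. Locally, and away from the vertex in the cone case, there are smooth functions $b_i\to b$ uniformly with
$$|\nabla b_i|\le C,\qquad\int|\nabla^2b_i-\lambda g_i|^2+\big||\nabla b_i|^2-\omega(b_i)\big|\to0 .\tag{9}$$

### 5.1. The conformal regularity scale

Let $\mathbb B_r\subset\mathbb R^4$ be the Euclidean ball. Call $B_r(x)\subset M$ *good* if $r\le\mathrm{diam}(M)/100$ and there is an oriented embedding $\Phi:\mathbb B_2\to M$ with
$$B_r(x)\subset\Phi(\mathbb B_1),\qquad\Phi(\mathbb B_2)\subset B_{10r}(x),\qquad\Phi^*g=u^2\gamma .$$
Here we require that $\gamma$ be scalar-flat, that the coordinates be $\gamma$-harmonic, and that $\|\gamma_{ab}-\delta_{ab}\|_{C^3}<1/100$. No bound is imposed on $u>0$.

A metric sufficiently $C^5$-close to the Euclidean one on $\mathbb B_3$ can be put in this gauge on $\mathbb B_2$. One solves linear Dirichlet problems for the conformal factor and for the coordinates, and the coordinate change is close to the identity. Thus
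$$\rho(x)=\sup\{R:\ B_r(y)\text{ is good whenever }d(x,y)+r<R\}$$
is positive. It is $1$-Lipschitz and scales like distance. On a limit we may assume that $\rho_i\to\rho:X\to[0,\infty]$. Put $\mathcal R=\{\rho>0\}$.

A scalar-flat Bach-flat metric satisfies $\Delta\mathrm{Ric}=\mathrm{Rm}*\mathrm{Ric}$ (see [TV]). Together with the Ricci equation in harmonic coordinates, this bounds all derivatives of $\gamma$ on compact subsets of $\mathbb B_2$.

**Lemma 4.** *The set $\mathcal R$ is an oriented smooth manifold with a Bach-flat conformal structure. Each relatively compact open subset admits embeddings $F_i$ into $M_i$, converging to the identity in the Gromov–Hausdorff sense, such that $F_i^*[g_i]$ converges smoothly. In good charts of fixed radius, locally, $u_i\ge c$, the $u_i$ are bounded in $L^4$, and the $\log u_i$ are bounded in $W^{1,2}$.*

*Proof.* Let $y_i\to y\in\mathcal R$. Fix $r<\min(\rho(y),1)$ and take charts $\Phi_i$ for $B_r(y_i)$. Then $\gamma_i\to\gamma$ smoothly on compact sets. Volume comparison gives $\int u_i^4\le C$.

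*The $\Phi_i$ are locally equicontinuous.* Morrey's inequality on three-spheres, applied to distance functions, gives
$$\big(\mathrm{diam}\,\Phi_i(\partial\mathbb B_\sigma(w))\big)^4\le C\sigma\int_{\partial\mathbb B_\sigma(w)}u_i^4 .$$
So for small $a$ there is $\sigma\in[a,\sqrt a]$ such that $S=\Phi_i(\partial\mathbb B_\sigma(w))$ has diameter $\eta\le C|\log a|^{-1/4}$.

The hypersurface $S$ separates $M_i$, and its outer side contains points at distance greater than $r$ from $S$. Suppose the inner side contains a point at distance $d$ from $S$, where $10\eta<d\le r$. For $z\in S$, each side then contains a ball of radius $d/2$ lying in $B_{2d}(z)\setminus B_{2\eta}(z)$.

Take the function equal to $\pm1$ on the two sides, and cut it off inside $B_{2\eta}(z)$ so that it vanishes on $B_\eta(z)$. Its Dirichlet energy is at most $C\eta^2$. The Poincaré inequality and noncollapsing give $d^4\le Cd^2\eta^2$. Hence the inner side has diameter at most $C\eta$. We may therefore assume that $\Phi_i\to\Phi$ locally uniformly.

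*The factors are bounded below.* Since $s_{g_i}\ge-12$,
$$\Delta_{\gamma_i}u_i\le2u_i^3.\tag{10}$$
Thus $\min(u_i,1)$ is a supersolution of $\Delta-2$. By the weak Harnack inequality and the $L^4$ bound, either the $u_i$ have positive lower bounds on compact sets, or a subsequence tends to $0$ in $L^1_{\rm loc}$. In the second case $\Phi$ is constant, contradicting $B_r(y_i)\subset\Phi_i(\mathbb B_1)$.

Consequently $\Phi_i(\mathbb B_a(w))\supset B_{ca}(\Phi_i(w))$ for small $a$, locally uniformly in $w$. So $\Phi$ is an open embedding and the inverse maps converge. Testing (10) against $\zeta^2/u_i$, with $\zeta$ a cutoff, bounds $\int\zeta^2|d\log u_i|^2$.

*The transition maps converge smoothly.* They converge locally uniformly to homeomorphisms, and they satisfy $T_i^*\gamma_i'=\lambda_i^2\gamma_i$. Both metrics are scalar-flat, so $\lambda_i$ is positive and harmonic. It is also bounded in $L^4$, so it converges smoothly. Its limit is positive because the limit map is not locally constant.

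The $T_i$ are thus isometries between smoothly convergent metrics, and so they converge smoothly. The usual Cheeger–Gromov patching of charts now gives the $F_i$. ∎

**Lemma 5.** *Let $X$ be a nonnegative limit that splits a line or is a cone. On $\mathcal R$, with the vertex removed in the cone case, the distance is locally that of a smooth metric $g$ in the limiting conformal class. This metric has $\mathrm{Ric}\ge0$. The function $b$ is smooth, with $\nabla^2b=\lambda g$ and $|\nabla b|^2=\omega(b)$.*

*Proof.* Work in a small chart. By Lemma 4 we may assume that $u_i\to u$ almost everywhere and in $L^2$, with $u\in L^4$.

Let $Z_i=\nabla^{g_i}b_i$. Since $u_i\ge c$, these fields are bounded with respect to $\gamma_i$. The pointwise norm of the trace-free part of the Lie derivative of the metric is conformally invariant. So (9) gives $(\mathcal L_{Z_i}\gamma_i)_0\to0$ in $L^2(\gamma_i)$.

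By ellipticity of the conformal Killing operator, the $Z_i$ converge almost everywhere to a smooth conformal Killing field $Z$. In the limit,
$$u^2|Z|_\gamma^2=\omega(b)>0,\qquad db=u^2\gamma(Z,\cdot).$$
A zero $w_0$ of $Z$ would force $u\ge c|w-w_0|^{-1}$, which is not in $L^4$. So $Z$ never vanishes, and
$$db=\omega(b)\,|Z|_\gamma^{-2}\,\gamma(Z,\cdot).$$
It follows that $b$ is smooth, and then so is $u$. For $g=u^2\gamma$, the field $Z=\nabla b$ is conformal Killing and has squared length $\omega(b)$. Hence $\nabla^2b=\lambda g$.

Pass to the weak $W^{1,2}$ limit in (1) with $f=\log u_i$. Concavity gives $\mathrm{Ric}(g)\ge0$.

It remains to identify the distance. Distance functions of $X$, read in the chart, have $\gamma$-gradient at most $u$. So $d_X\le d_g$. By (10), $\Delta_{\gamma_i}(u-u_i)_+\ge-C$. Since $(u-u_i)_+\to0$ in $L^2$, the local maximum principle on small balls shows that it tends to $0$ locally uniformly. Thus $g_i\ge(1-o(1))g$, and $d_X\ge d_g$ locally. ∎

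**Lemma 6.**

(a) *If a nonnegative limit is $\mathbb R^4$ and $\mathcal R=\mathbb R^4$, then $\rho\equiv\infty$.*

(b) *In any limit, a point having $\mathbb R^4$ as a tangent cone lies in $\mathcal R$.*

*Proof.* (a) On each bounded set $\rho_i\ge c$, so balls of radius less than $c$ are good. By Lemmas 4 and 5 the conformal structures converge smoothly to the Euclidean one. For radii $r$ in a fixed interval $[c,R]$, the maps $w\mapsto F_i(y+2rw)$ therefore give good charts after the gauge adjustment.

(b) Suppose $\rho(y)=0$. Take $y_i\to y$ and $R_i=\rho_i(y_i)^{-1/2}$. Starting at $y_i$, move from a point $z$ to a point of $B_{R_i\rho_i(z)}(z)$ where $\rho_i<\rho_i(z)/2$, for as long as this is possible. The process stops at points $z_i\to y$.

Rescale so that $\rho_i(z_i)=1$. The new limit has $\rho\ge\frac12$ everywhere. By volume convergence at $y$ and Bishop–Gromov, its volume ratio is Euclidean, so it is $\mathbb R^4$. This contradicts (a). ∎

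### 5.2. Singularities are isolated

We need one computation. Suppose the product of a surface of constant curvature $K_0$ and a surface of curvature $K$ is Bach-flat. Then
$$\Delta K=K_0^2-K^2.\tag{11}$$
Indeed, $|W|^2$ is a fixed multiple of $(K_0+K)^2$. A conformal variation $e^{2\phi}$ of the second factor changes $\int(K_0+K)^2dA$, to first order, by $2\int\phi\,(-\Delta K+K_0^2-K^2)\,dA$.

**Proposition 7.** *Let $X$ be a nonnegative limit. If $X$ splits a line, then $\mathcal R=X$. If $X$ is a cone, then $\mathcal R$ contains every point except possibly the vertex.*

*Proof.* Tangent cones at the points in question split a line. By Lemma 6(b), it suffices to show that every nonnegative limit $\mathbb R^k\times C(Y)$ with $k\ge1$ is $\mathbb R^4$.

Take a counterexample with $k$ maximal, so $k\le2$. Tangent cones off the axis $\mathbb R^k$ split $\mathbb R^{k+1}$, and hence are Euclidean. By Lemmas 5 and 6, $\mathcal R$ is exactly the complement of the axis, and $Y$ is a smooth closed oriented manifold. It is connected by the splitting theorem.

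*Case $k=1$.* Since $\mathrm{Ric}\ge0$, the surface $Y$ has $K\ge1$. The regular set is conformal to $\mathcal H^2\times Y$, so (11) gives $\int_Y(1-K^2)=0$. Hence $Y$ is the unit sphere, a contradiction.

*Case $k=2$.* An *$\epsilon$-splitting map* is a harmonic map $v:B_r\to\mathbb R^2$ with $|\nabla v|\le1+\epsilon$, for which the averages of $|\langle\nabla v^a,\nabla v^b\rangle-\delta^{ab}|^2$ and $r^2|\nabla^2v|^2$ are less than $\epsilon^2$.

We use the Slicing Theorem of [CN, §1], which assumes only a lower Ricci bound. Let $x_i$ converge to the vertex. After subtracting good values tending to $0$, that theorem gives $\epsilon_i\to0$ and harmonic maps $v_i:B_2(x_i)\to\mathbb R^2$ converging to the projection, with the following property:

> For each $z\in v_i^{-1}(0)\cap B_1(x_i)$ and each $r\le\frac12$, there is $A\in GL_2(\mathbb R)$ such that $Av_i$ is an $\epsilon_i$-splitting map on $B_r(z)$.

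We also use a degree argument. Whenever continuous maps converge to the projection of a limit $\mathbb R^2\times S$, every point of $\mathcal R\cap(\{0\}\times S)$ is a limit of their zeros. To see this, compose them with $F_i$ on a small disc in the $\mathbb R^2$ direction.

Let $z_i$ minimize $\rho_i$ on $v_i^{-1}(0)\cap\overline{B_{1/2}(x_i)}$. On the limiting slice, $\rho$ vanishes exactly at the vertex. So the degree argument shows that $r_i=\rho_i(z_i)\to0$, and that $z_i$ tends to the vertex.

Rescale distances by $r_i^{-1}$ about $z_i$. The resulting nonnegative limit $X'$ has Euclidean volume growth, and $\rho=1$ at its base point.

Let $A_i$ be the matrix for the radius $r_i$. For fixed $R\ge1$, the matrix for the radius $Rr_i$ differs from $A_i$ by an asymptotically orthogonal factor, since both give almost orthonormal gradients on $B_{r_i}(z_i)$. So, as in [CN], the rescaled maps $A_iv_i$ converge to the projection of a splitting $X'=\mathbb R^2\times S$.

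By minimality and the degree argument, at each point of $\{0\}\times S$ either $\rho=0$ or $\rho\ge1$. Since $S$ is connected and $\rho$ is continuous, $\rho\ge1$ on the whole slice. By Lemma 5, $S$ is a smooth complete surface with $K\ge0$. By Lemma 6(b), $\mathcal R=X'$.

Equation (11) now reads $\Delta K=-K^2$. A complete surface with $K\ge0$ is parabolic, so the nonnegative superharmonic function $K$ is constant, and hence zero. Euclidean volume growth gives $X'=\mathbb R^4$. This contradicts Lemma 6(a). ∎

## 6. Proof of Theorem C

### 6.1. Counting homology

Let $M$ be as in §5, with $\mathrm{Ric}\ge-3$. Let $\mathcal V(y,r)\in(0,1]$ be $\mathrm{vol}\,B_r(y)$ divided by the volume of an $r$-ball in $\mathcal H^4$. It is nonincreasing in $r$.

Call $(y,r)$ *compressible* if $B_{3r}(y)$ can be deformed into $B_{r/2}(y)$ within $B_{5r}(y)$.

**Lemma 8.** *For each $v>0$ there is $\delta\in(0,\frac1{10})$ with the following property. If $\mathrm{vol}\,B_1(y)\ge v$, $r\le\delta^2$ and*
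$$\mathcal V(y,\delta r)-\mathcal V(y,r/\delta)<\delta,$$
*then $(y,r)$ is compressible.*

*Proof.* Otherwise take counterexamples with $\delta\to0$ and rescale so that $r=1$. The limit has constant volume ratio, so it is a cone. By Proposition 7 and Lemma 5, the distance $d$ from the vertex is smooth away from the vertex.

Cut off $-\nabla d$ so that it is supported in $\{\frac15<d<4\}$ and unchanged on $\{\frac13\le d\le\frac72\}$. Push this field forward by $F_i$ and extend it by zero. For large $i$ its flow gives the required deformation, a contradiction. ∎

We now use Gromov's counting scheme [G], with volume monotonicity in place of Toponogov's theorem. Fix a coefficient field, and let $\mathfrak c(x,r)$ be the rank of $H_*(B_r(x))\to H_*(B_{10r}(x))$.

**Proposition 9.** *If $\mathrm{vol}\,B_1(x)\ge v$, then $\mathfrak c(x,R)\le C(v,R)$.*

*Proof.* We recall Gromov's covering lemma [G; see also Ch]. Take finitely many chains of open sets $U_a^0\subset\dots\subset U_a^5$ in a four-manifold, and write $U_J^k=\bigcap_{a\in J}U_a^k$. Then the rank of $H_*(\bigcup U_a^0)\to H_*(\bigcup U_a^5)$ is at most the sum, over $k$ and nonempty $J$, of the ranks of $H_*(U_J^k)\to H_*(U_J^{k+1})$.

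Let $r\le R$ and $\lambda<1$. Cover $B_r(x')$ by at most $C(R,\lambda)$ balls of radius $r''=20^{-5}\lambda r$, with centres $y_a\in B_r(x')$. Put $U_a^k=B_{20^kr''}(y_a)$. If $U_J^k\ne\emptyset$ and $a\in J$, then
$$U_J^k\subset B_{20^kr''}(y_a)\subset B_{10\cdot20^kr''}(y_a)\subset U_J^{k+1}.$$
Hence
$$\mathfrak c(x',r)\le C(R,\lambda)\,\mathfrak c(y,r')\quad\text{for some }y\in B_r(x'),\ r'\le\lambda r.\tag{12}$$

Choose $\delta$ from Lemma 8, using a volume bound valid at all points of $B_{R+1}(x)$. One application of (12) reduces the problem to bounding $\mathfrak c(x_0,r_0)$, where $x_0\in B_R(x)$ and $r_0\le\delta^2$. Define $(x_j,r_j)$ inductively.

* If some $(y,r_j)$ with $y\in B_{2r_j}(x_j)$ is compressible, set $(x_{j+1},r_{j+1})=(y,r_j/2)$. Then $\mathfrak c(x_j,r_j)\le\mathfrak c(x_{j+1},r_{j+1})$.
* Otherwise choose $(x_{j+1},r_{j+1})$ by (12) with $\lambda=\delta^2$. This costs a bounded factor.

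The centres converge to a point $y\in B_{R+1}(x)$. If step $j$ is of the second kind, then $d(x_j,y)\le r_j+4\delta^2r_j<2r_j$. So $(y,r_j)$ is not compressible, and $\mathcal V(y,\cdot)$ drops by at least $\delta$ on $[\delta r_j,r_j/\delta]$.

These intervals have disjoint interiors, so there are at most $1/\delta$ steps of the second kind. Finally, $\mathfrak c(x_j,r_j)=1$ once $r_j$ is less than the injectivity radius. ∎

Taking $R=D+1$ proves **Theorem C(1)**.

### 6.2. Replacing the volume bound by a Yamabe bound

Let $M$ be as in Theorem C(2). Let $\sigma:[0,D]\to M$ be a minimizing geodesic with $D=\mathrm{diam}\,M$, and put $m(t)=\min(t,D-t)$.

A *neck at $t$* consists of a three-dimensional spherical space form $N$ of diameter $\ell<m(t)/1000$ and an embedding
$$F:[-100\ell,100\ell]\times N\to M.$$
We require that $F$ change distances by less than $\ell/100$. We also require that, for some $\nu\in N$, the point $F(a,\nu)$ lie within $\ell/100$ of $\sigma(t+a)$ for every $a$.

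**Lemma 10.** *There is $v=v(\mathcal Y)>0$, less than half the volume of $\mathbb B_1$, such that a neck at $t\in(0,D)$ exists whenever*
$$\mathrm{vol}\,B_{m(t)}(\sigma(t))\le v\,m(t)^4.\tag{13}$$

*Proof.* Take counterexamples with $v\to0$. Choose $r_i<m(t_i)$ so that $B_{r_i}(\sigma_i(t_i))$ has half the Euclidean volume. Then $r_i/m(t_i)\to0$.

After rescaling by $r_i^{-1}$, the geodesics converge to a line, so the limit splits as $\mathbb R\times N$. By Proposition 7 and Lemmas 4 and 5, it is smooth and self-dual with $\mathrm{Ric}\ge0$, and the conformal structures converge smoothly. Reflection in the $\mathbb R$ factor reverses orientation, so $W=0$. Therefore $N$ has constant nonnegative curvature.

Suppose $N$ is flat. The Yamabe inequality is conformally invariant, so it passes to the limit:
$$\mathcal Y\|\phi\|_{L^4}^2\le6\int|d\phi|^2,\qquad\phi\in C_c^\infty(\mathbb R\times N).$$
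Testing with cutoffs of large balls gives Euclidean volume growth. The limit is then $\mathbb R^4$, contrary to the choice of $r_i$.

So $N$ is a spherical space form, and the maps $F_i$ give necks for large $i$. This is a contradiction. ∎

Since $M$ is simply connected, each cross-section $S_a=F(\{a\}\times N)$ of a neck separates $M$. For $|a|\le10\ell$, the endpoints of $\sigma$ lie on opposite sides of $S_a$. Indeed, the points $\sigma(t\pm50\ell)$ do, and beyond them $\sigma$ stays at distance at least $50\ell$ from $\sigma(t)$.

Let $I_t,J_t\subset H_2(M;\mathbb Q)$ be the images of the second homology of the two sides of $S_0$. Here $I_t$ belongs to the side containing $\sigma(0)$. Since $H_1(N;\mathbb Q)=0$, Mayer–Vietoris gives
$$H_2(M;\mathbb Q)=I_t+J_t .$$

These subspaces are independent of the choice of neck and locally constant in $t$. To see this, take necks at $t$ and $t'$ with $\ell\ge\ell'$ and $|t-t'|\le\ell$. The middle section of the second neck lies in $F((-5\ell,5\ell)\times N)$. So each of its sides is sandwiched between the corresponding sides of $S_{-5\ell}$ and $S_{5\ell}$, which have the same image in homology.

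If (13) fails at $D/2$, then Theorem C(1) applies after rescaling. Otherwise let $[t_0,t_1]\subset(0,D)$ be the maximal interval containing $D/2$ on which (13) holds. Equality holds in (13) at both endpoints, and
$$H_2(M;\mathbb Q)=I_{t_0}+J_{t_1}.$$

Let $z$ lie on the $\sigma(0)$ side of the neck at $t_0$. A shortest path from $z$ to $\sigma(D)$ crosses $S_0\subset B_{2\ell}(\sigma(t_0))$. Hence
$$D\ge d(z,\sigma(t_0))+(D-t_0)-4\ell .$$
So this whole side lies in $B_{2t_0}(\sigma(t_0))$. Rescale by $t_0^{-1}$ and apply Proposition 9 to get $\dim I_{t_0}\le C(v,2)$. The same argument bounds $\dim J_{t_1}$.

This proves **Theorem C(2)**. Together with Proposition 3, it proves **Theorem B**. ∎

## References

[A] M. Anderson, *Convergence and rigidity of manifolds under Ricci curvature bounds*, Invent. Math. 102 (1990).

[CGY] S.-Y. A. Chang, M. Gursky, P. Yang, *An equation of Monge–Ampère type in conformal geometry, and four-manifolds of positive Ricci curvature*, Ann. of Math. 155 (2002).

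[Ch] J. Cheeger, *Critical points of distance functions and applications to geometry*, Lecture Notes in Math. 1504 (1991).

[CC1] J. Cheeger, T. Colding, *Lower bounds on Ricci curvature and the almost rigidity of warped products*, Ann. of Math. 144 (1996).

[CC2] J. Cheeger, T. Colding, *On the structure of spaces with Ricci curvature bounded below I*, J. Differential Geom. 46 (1997).

[CN] J. Cheeger, A. Naber, *Regularity of Einstein manifolds and the codimension 4 conjecture*, Ann. of Math. 182 (2015); arXiv:1406.6534.

[Co] T. Colding, *Ricci curvature and volume convergence*, Ann. of Math. 145 (1997).

[E] P. Ehrlich, *Metric deformations of curvature I*, Geom. Dedicata 5 (1976).

[G] M. Gromov, *Curvature, diameter and Betti numbers*, Comment. Math. Helv. 56 (1981).

[L] C. LeBrun, *Explicit self-dual metrics on $\mathbb{CP}_2\#\cdots\#\mathbb{CP}_2$*, J. Differential Geom. 34 (1991).

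[LNN] C. LeBrun, S. Nayatani, T. Nitta, *Self-dual manifolds with positive Ricci curvature*, Math. Z. 224 (1997); arXiv:dg-ga/9411001.

[LS] P. Li, R. Schoen, *$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds*, Acta Math. 153 (1984).

[O] T. Ozuch, *Positive Einstein metrics on infinitely many four-manifolds*, arXiv:2610.08052.

[P] G. Perelman, *Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers*, in Comparison Geometry, MSRI Publ. 30 (1997).

[SC] L. Saloff-Coste, *Uniformly elliptic operators on Riemannian manifolds*, J. Differential Geom. 36 (1992).

[SY] J.-P. Sha, D. Yang, *Positive Ricci curvature on compact simply connected 4-manifolds*, Proc. Sympos. Pure Math. 54, Part 3 (1993).

[TV] G. Tian, J. Viaclovsky, *Moduli spaces of critical Riemannian metrics in dimension four*, Adv. Math. 196 (2005).
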